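\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PG}{\overline{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\Hy}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Smooth curves of every genus in the quotients $\SL_2(\C)/\Gamma$}
\author{Claude}
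\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every compact quotient of $\SL_2(\C)$ contains embedded compact Riemann surfaces of every genus $g\ge 2$. This solves the problem of Ghys and Huckleberry--Winkelmann in its embedded form. The same holds for the quotient by any finitely generated, non-elementary, discrete subgroup. The curves are glued from twisted cubics along a rigid polyhedron, and double points are excluded by Galois conjugation.
\end{abstract}

\maketitle

\section{Introduction}
Let $G=\SL_2(\C)$, let $\g$ be its Lie algebra, and let $\Gamma<G$ be a discrete subgroup. We work with the complex threefold
$$
Y=\Gamma\backslash G,
$$
which inversion identifies with $G/\Gamma$. A \emph{smooth curve} in $Y$ is a compact, connected, complex submanifold of dimension one. We call $\Gamma$ \emph{non-elementary} if it is not virtually abelian. For a discrete group this is equivalent to being Zariski dense in $G$.

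\subsection{Smooth curves}
When $Y$ is compact it contains no complex surfaces, by a theorem of Huckleberry--Margulis \cite{h-m}. It does contain smooth elliptic curves, which lie over the closed geodesics of $\Gamma\backslash\mathbb{H}^3$. Ghys \cite{ghys} and Huckleberry--Winkelmann \cite{h-w} asked whether there are curves of higher genus. We prove that there are, in every genus, and that they can be taken to be submanifolds.

\begin{theorem}\label{thm-main}
Let $\Gamma<\SL_2(\C)$ be a finitely generated, non-elementary, discrete subgroup, for example a lattice. Then $Y$ contains smooth curves of genus $g$ for every $g\ge 2$. Their isomorphism classes form a Zariski dense subset of the moduli space $\M_g$.
\end{theorem}

\begin{remark}
Earlier work concerns holomorphic \emph{maps} from Riemann surfaces to $Y$. These correspond to holomorphic connections on the trivial bundle with monodromy in $\Gamma$, see \cite{ghys} and \cite{c-d-h-l}. Biswas--Dumitrescu--Heller--Heller \cite{b-d-h-h} gave the first higher genus example in a compact quotient. Lin--Markovi\'c \cite{l-m} proved that every compact quotient receives $\pi_1$-injective holomorphic maps from a dense set of Riemann surfaces in each sufficiently large genus. Their theorem leaves open whether any of these maps is injective, or an immersion. The curves constructed here are of a different kind: their fundamental groups map to $\Gamma$ through a free group.
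\end{remark}

\begin{remark}
The theorem fails for every elementary group. Such a group has a finite index subgroup $\Gamma_0$ contained in a connected one-dimensional algebraic subgroup $B<G$. The variety $B\backslash G$ is quasi-affine. Hence a compact curve in $\Gamma_0\backslash G$ lies in a fibre $\Gamma_0\backslash B$, and has genus one.
\end{remark}

\subsection{The strategy}
A curve in a threefold is not expected to have double points. However, the expected dimension of the space of curves in $Y$ is zero, and the evident deformations are translations, which preserve double points. So the usual general position argument is not available. Our curves depend on finitely many elements of $\Gamma$, and these have to be chosen to satisfy infinitely many conditions, one for each deck transformation.

\vskip .1cm
\noindent
\textbf{Step 1: The limiting configuration.}
There is a twisted cubic in $G$ with three cylindrical ends. We take one translate of it for each face of an equilateral polyhedron with $g+1$ vertices, and one elliptic curve in $Y$ for each edge. The two ends belonging to an edge spiral onto its elliptic curve in opposite directions.

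\vskip .1cm
\noindent
\textbf{Step 2: Separating the pieces.}
We arrange that the elliptic curves are defined over independent quadratic extensions of a field containing the entries of $\Gamma$. An unwanted intersection on a cubic then produces eight Galois conjugate intersections, all caused by the \emph{same} element of $\Gamma$. A dimension count shows that for a general configuration no element of $G$ can do this. Thus the infinitely many conditions follow from a single Zariski open one.

\vskip .1cm
\noindent
\textbf{Step 3: Closing up.}
We cut the ends after many turns and join them in pairs. The linearised problem is solvable because the polyhedron is rigid. The two ends of a pair approach their elliptic curve along independent normal directions, and this makes the resulting neck embedded.

\begin{remark}
Opening nodes by an implicit function theorem in a Wiener algebra is a method we take from Traizet's work on minimal and constant mean curvature surfaces \cite{traizet-1}, \cite{traizet-2}. The use of $p$-adic closures to find elements with independent splitting fields is due to Prasad--Rapinchuk \cite{p-r}, and the embedding into $\Q_p$ that we need is a variant of Cassels' theorem \cite{cassels}.
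\end{remark}

\subsection{Organisation of the paper}
Section \ref{section-config} defines the limiting configuration and states the two main propositions. In Section \ref{section-proof} we deduce Theorem \ref{thm-main} from them. The gluing proposition is proved in Section \ref{section-glue}. Section \ref{section-arith} constructs the elements of $\Gamma$ which are used in Section \ref{section-separate} to prove the separation proposition.

\section{The limiting configuration}\label{section-config}
We fix $\Gamma$ as in Theorem \ref{thm-main}, and $g\ge2$. Set $H=\diag(1,-1)$, $a(x)=\diag(x,x^{-1})$, and $A=\{a(x):x\in\C^*\}$. The two coordinate lines of $\C^2$ are denoted by $o_1,o_2\in\PP^1$, and $\PG=\mathrm{PGL}_2(\C)$. We identify $\R^3$ with the space of traceless Hermitian matrices, so that the unit vectors are the matrices with eigenvalues $\pm1$ and $\SU(2)$ acts by rotations.

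\subsection{The twisted cubic}
Let $\omega=\exp(2\pi i/3)$ and $P=\PP^1\setminus\{1,\omega,\omega^2\}$. Define $f:P\to G$ by
$$
f(z)=\frac{1}{\sqrt2\,(1-z^3)}\begin{bmatrix}1+2z^3&-3z\\-3z^2&2+z^3\end{bmatrix}.
$$
The four entries of the matrix form a basis of the polynomials of degree at most three. Hence $f$ is an injective immersion, even as a map to $\PG$. Differentiation gives
\begin{equation}\label{eq-form}
f^{-1}df=\frac{3\,dz}{z^3-1}\begin{bmatrix}0&1\\z&0\end{bmatrix}
=\sum_{j=0}^2\frac{L_j\,dz}{z-\omega^j},\qquad
L_j=\begin{bmatrix}0&\omega^j\\ \omega^{-j}&0\end{bmatrix}.
\end{equation}
The $L_j$ are unit vectors with sum zero. We also have the symmetry
\begin{equation}\label{eq-sym}
f(\omega z)=\Delta f(z)\Delta^{-1},\qquad \Delta=\diag(\omega,1).
\end{equation}
Let $b_j=[\omega^j:-1]\in\PP^1$. These three points are permuted cyclically by $\Delta$.

\begin{lemma}\label{lemma-end}
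Let $x$ be a nonzero multiple of $z-\omega^j$, and let $c\in G$. If $c\,o_2=b_j$, then $a(x)^{-1}c^{-1}f$ extends to a holomorphic $G$-valued map near $x=0$. If $c\,o_1=b_j$, the same holds for $a(x)c^{-1}f$.
\end{lemma}
\begin{proof}
By (\ref{eq-sym}) we may take $j=0$. If $c\,o_2=b_0$, the first row of $c^{-1}f$ is a multiple of the sum of the rows of $f$. This sum is
$$
\frac{(1-z)^2}{\sqrt2\,(1-z^3)}\,(1+2z,\ 2+z),
$$
which vanishes at $z=1$. The second row has at most a simple pole. So $a(x)^{-1}c^{-1}f$ is holomorphic, and its determinant is one. In the other case the rows exchange their roles.
\end{proof}

\begin{lemma}\label{lemma-irr}
The elements $f(z)^{-1}f(z')$ generate a Zariski dense subgroup of $G$, and so do the elements $f(z')f(z)^{-1}$. In particular, for every $b\in\PP^1$ the maps $z\mapsto f(z)b$ and $z\mapsto f(z)^{-1}b$ are non-constant.
\end{lemma}
\begin{proof}
The Lie algebra of the Zariski closure of the first group contains all values of (\ref{eq-form}), and these generate $\g$. The second group is conjugate to the first by any value of $f$.
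\end{proof}

\subsection{The polyhedron}\label{section-poly}
Start with the sphere made of two triangles, and map it onto a unit equilateral triangle in $\R^3$. Now repeat the following step $g-2$ times: choose a face, erect a regular tetrahedron on it, and replace the face by the other three faces of the tetrahedron. The result is a triangulated sphere with $2g-2$ faces and $3g-3$ edges, mapped to $\R^3$ so that all edges have length one. The map need not be injective. We denote faces by $v$, edges by $e$, and the set of edges by $\Ed$.

Orient the sphere. Every oriented edge $h$ belongs to the oriented boundary of exactly one face $v$, and we write $h\in v$. Let $R_h\in\R^3$ be the vector of $h$, and let $\bar h$ be the opposite edge. Then
\begin{equation}\label{eq-balance}
R_{\bar h}=-R_h,\qquad \sum_{h\in v}R_h=0.
\end{equation}
Choose a positive orientation of each edge $e$, and let $R_e$ be its vector. We put $s_h=1$ if $h$ is positive and $s_h=-1$ otherwise. Whenever $h$ and $e$ occur together, $e$ is the edge underlying $h$.

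Label the sides of each face $v$ as $h_0,h_1,h_2$. Choose $k_v,n_e\in\SU(2)$ such that
$$
k_v^{-1}L_jk_v=R_{h_j},\qquad n_e^{-1}Hn_e=R_e.
$$
This is possible because any two ordered triples of unit vectors with sum zero differ by a rotation.

\subsection{Configurations}
Suppose that for every edge $e$ we are given a loxodromic element
$$
\gamma_e=y_e\,a(q_e)\,y_e^{-1}\in\Gamma,\qquad y_e\in G,\quad 0<|q_e|<1,
$$
and for every oriented edge $h$ an element $\alpha_h\in\Gamma$. Label the fixed points of $\alpha_h\gamma_e\alpha_h^{-1}$ by
\begin{equation}\label{eq-points}
(p_h^+,p_h^-)=\begin{cases}\alpha_hy_e(o_2,o_1),& s_h=1,\\ \alpha_hy_e(o_1,o_2),& s_h=-1.\end{cases}
\end{equation}
We call these data a \emph{configuration} if all the points $p_h^\pm$ are distinct. In that case we choose $m_v\in G$ with $m_vb_j=p^+_{h_j}$ for $j=0,1,2$, and set
$$
F_v=m_v\,f\,k_v:P\to G,\qquad E_e=\Gamma y_eAn_e\subset Y.
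$$
The group $Q_e=\{\mu\in\C^*:y_ea(\mu)y_e^{-1}\in\Gamma\}$ is discrete and contains $q_e$. Therefore $E_e\cong\C^*/Q_e$ is a smooth elliptic curve.

\begin{definition}
A configuration is \emph{separated} if the maps $\Gamma F_v:P\to Y$ are injective, and their images together with the curves $E_e$ are pairwise disjoint.
\end{definition}

The following proposition is proved in Section \ref{section-separate}.

\begin{proposition}\label{prop-separate}
There exists a separated configuration.
\end{proposition}

\subsection{The ends}
Let $h=h_j\in v$, and let $x_h$ be a nonzero multiple of $z-\omega^j$. By Lemma \ref{lemma-end}, near the puncture $\omega^j$ we have
\begin{equation}\label{eq-end}
F_v=\alpha_h\,y_e\,a(x_h)^{s_h}\,g_h(x_h),
\end{equation}
where $g_h$ is holomorphic and $G$-valued near $0$. The residue of $F_v^{-1}dF_v$ there equals both $R_h=s_hR_e$ and $s_h\,g_h(0)^{-1}Hg_h(0)$. Thus $g_h(0)\in An_e$, and we rescale $x_h$ so that
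$$
g_h(0)=n_e.
$$
Write $g_h(x)=(1+xS_h+O(x^2))n_e$. Let $\m\subset\g$ be the plane of off-diagonal matrices.

\begin{lemma}\label{lemma-normal}
The off-diagonal parts of $S_h$ and $S_{\bar h}$ form a basis of $\m$.
\end{lemma}
\begin{proof}
By (\ref{eq-end}),
$$
n_e(F_v^{-1}dF_v)n_e^{-1}=\Big(\frac{s_hH}{x_h}+C+O(x_h)\Big)dx_h,\qquad C=S_h+s_h[H,S_h].
$$
The constant term of (\ref{eq-form}) at $z=1$ is $\frac12(J-L_0)$, where $J=\left[\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right]$. The matrix $J$ is anti-Hermitian and $\tr(JL_0)=0$. By (\ref{eq-sym}), $C$ is a nonzero multiple of the image of $J-L_0$ under a unitary conjugation which takes $L_0$ to $s_hH$. This conjugation takes $J$ to an off-diagonal anti-Hermitian matrix, so $|C_{12}|=|C_{21}|\ne0$. On the other hand,
$$
C_{12}=(1+2s_h)(S_h)_{12},\qquad C_{21}=(1-2s_h)(S_h)_{21}.
$$
Hence $|(S_h)_{21}|/|(S_h)_{12}|$ equals $3$ for one orientation of the edge and $1/3$ for the other.
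\end{proof}

\subsection{Joining the ends}
For $\rho=(\rho_e)\in(\C^*)^{\Ed}$ close to $0$, let
$$
P_v(\rho)=\{z\in\PP^1:\ |x_h(z)|\ge|\rho_e|\ \text{ for all } h\in v\}.
$$
Glue these pairs of pants along their boundary circles by the relations $x_hx_{\bar h}=\rho_e^2$. The result is a closed connected Riemann surface $X(\rho)$ of genus $g$. For $N=(N_e)\in\Z^{\Ed}$, we write $N\to\infty$ when $\min N_e\to\infty$, and we say that $N$ is large when $\min N_e$ is large. The next proposition is proved in Section \ref{section-glue}.

\begin{proposition}\label{prop-glue}
Fix a configuration. For every large $N$ there exist $\rho_e\in\C^*$, $\sigma_e\in\C$, and continuous maps $\xi_v:P_v(\rho)\to\g$, holomorphic in the interior, with the following properties:
\begin{itemize}
\item[(a)] $\rho_e$, $\sigma_e$ and $\sup|\xi_v|$ tend to $0$ as $N\to\infty$;
\item[(b)] $\rho_e^2\exp(\sigma_e)=q_e^{N_e}$;
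\item[(c)] if $h\in v$ is positive and $\bar h\in v'$, then along the corresponding circle in $X(\rho)$ we have
$$
g_h(x_h)\exp\xi_v=\exp(\sigma_eH)\,g_{\bar h}(x_{\bar h})\exp\xi_{v'};
$$
\item[(d)] no nonzero holomorphic germ at $0\in\C^{\Ed}$ vanishes at $\rho=\rho(N)$ for all large $N$.
\end{itemize}
\end{proposition}

\section{Proof of Theorem \ref{thm-main}}\label{section-proof}
In this section we assume Propositions \ref{prop-separate} and \ref{prop-glue}. Fix a separated configuration and let $X_N=X(\rho(N))$.

\subsection{The map}
Define $\Phi_N:X_N\to Y$ by
$$
\Phi_N=\Gamma F_v\exp\xi_v\quad\text{on } P_v(\rho).
$$
We check that these pieces fit together. Let $h\in v$ be positive and $\bar h\in v'$. For small $r>0$, the \emph{neck} $\mathcal{N}_e(r)\subset X_N$ is the annulus $|\rho_e|^2/r\le|x|\le r$ with the coordinate $x=x_h=\rho_e^2/x_{\bar h}$. Define on it
\begin{equation}\label{eq-neck}
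W(x)=\begin{cases}g_h(x_h)\exp\xi_v,&|x|\ge|\rho_e|,\\ \exp(\sigma_eH)\,g_{\bar h}(x_{\bar h})\exp\xi_{v'},&|x|\le|\rho_e|.\end{cases}
\end{equation}
By (c) the map $W$ is continuous, so it is holomorphic by Morera's theorem. By (\ref{eq-end}) and (b), the map $y_ea(x)W(x)$ equals $\alpha_h^{-1}F_v\exp\xi_v$ on the first half of the neck, and $\gamma_e^{N_e}\alpha_{\bar h}^{-1}F_{v'}\exp\xi_{v'}$ on the second half. Thus $\Phi_N$ is well defined and holomorphic, and on the neck
\begin{equation}\label{eq-Phi}
\Phi_N(x)=\Gamma y_e\,a(x)\,W(x).
\end{equation}

\subsection{The necks are embedded}

\begin{lemma}\label{lemma-neck}
There is $r>0$ such that, for all large $N$, the restriction of $\Phi_N$ to each $\mathcal{N}_e(r)$ is an injective immersion.
\end{lemma}
\begin{proof}
Consider the map
$$
(\C^*/Q_e)\times\m\to Y,\qquad(\mu,\nu)\mapsto\Gamma y_e\,a(\mu)\exp(\nu)\,n_e.
$$
It is injective on the compact set $\{\nu=0\}$ and is a local biholomorphism along it. So it identifies some set $\{|\nu|<\epsilon\}$ with a neighbourhood of $E_e$, on which $\nu$ becomes a holomorphic function.

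Fix a small $r_0>0$. For large $N$, the map $Wn_e^{-1}$ is uniformly close to the identity on $\mathcal{N}_e(r_0)$. Hence it factors uniquely as $\exp(t(x)H)\exp\nu_N(x)$, with $t$ and $\nu_N$ small and holomorphic, and $\nu_N$ valued in $\m$. By (\ref{eq-Phi}) we have $\nu\circ\Phi_N=\nu_N$. It is therefore enough to show that $\nu_N$ is an injective immersion on a smaller neck.

Split the Laurent series of $\nu_N$ as
$$
\nu_N(x)=c_N+\varphi_N(x)+\psi_N(\rho_e^2/x),
$$
where $\varphi_N$ and $\psi_N$ are holomorphic on the disc of radius $r_0$ and vanish at $0$. Let $\varphi$ and $\psi$ be the $\m$-components of $g_hn_e^{-1}$ and $g_{\bar h}n_e^{-1}$ in the same factorisation. We compute $\varphi_N$ by a Cauchy integral over $|x_h|=r_0$, and $\psi_N$ by one over $|x_{\bar h}|=r_0$. Then (a) gives $\varphi_N\to\varphi$ and $\psi_N\to\psi$, locally uniformly on the disc.

By Lemma \ref{lemma-normal}, $\varphi'(0)$ and $\psi'(0)$ form a basis of $\m$. So there is $r>0$ such that, for large $N$, the map $(x,x')\mapsto\varphi_N(x)+\psi_N(x')$ embeds the bidisc $|x|,|x'|\le r$. Restricting it to the curve $xx'=\rho_e^2$ proves the lemma.
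\end{proof}

\subsection{The curves are embedded}
Consider a sequence $N\to\infty$ and points $u_N\in X_N$. After passing to a subsequence, one of two things happens.
\begin{itemize}
\item[(1)] The points $u_N$ lie in $P_v(\rho)$ for a fixed $v$ and converge to some $u\in P$. Then $\Phi_N(u_N)\to\Gamma F_v(u)$.
\item[(2)] The points $u_N$ lie in $\mathcal{N}_e(r_N)$ for a fixed $e$, with $r_N\to0$. Then $W(u_N)\to n_e$. By (\ref{eq-Phi}) and the compactness of $E_e$, we may assume that $\Phi_N(u_N)$ converges to a point of $E_e$.
\end{itemize}

Suppose that $\Phi_N(u_N)=\Phi_N(u'_N)$ with $u_N\ne u'_N$ along some sequence $N\to\infty$. The configuration is separated, so along a subsequence either both points are of type (1) with the same $v$ and the same limit $u$, or both are of type (2) with the same $e$. In the first case, $\Phi_N$ converges uniformly near $u$ to the immersion $\Gamma F_v$. It is then injective on a fixed neighbourhood of $u$ for large $N$, which is a contradiction. The second case contradicts Lemma \ref{lemma-neck}.

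The same alternative shows that $\Phi_N$ has no critical points for large $N$. Thus $\Phi_N(X_N)$ is a smooth curve of genus $g$ for every large $N$.

Finally, the plumbing parameters $\rho_e^2$ are coordinates on the versal deformation space of the stable curve $X(0)$, see \cite[Chapter XI]{a-c-g}. If all $X_N$ with $N$ large belonged to a proper subvariety of $\M_g$, its closure in the Deligne--Mumford compactification would give a nonzero holomorphic germ vanishing at all these $\rho(N)$. This contradicts (d), and the theorem is proved. \qed

\section{Opening the nodes}\label{section-glue}
In this section we prove Proposition \ref{prop-glue}. Throughout, $h\in v$ is the positive orientation of the edge $e$, and $\bar h\in v'$, except where $h$ is said to be arbitrary.

\subsection{Rigidity of the polyhedron}
Fix a face $v_0$. Let $\mathcal{V}$ be the space of pairs $(\kappa,\sigma)$, where $\kappa=(\kappa_v)$ has entries in $\g$, $\kappa_{v_0}=0$, and $\sigma\in\C^{\Ed}$. Define
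$$
\mathcal{L}:\mathcal{V}\to\g^{\Ed},\qquad \mathcal{L}(\kappa,\sigma)_e=\kappa_v-\kappa_{v'}-\sigma_eR_e,
$$
and
$$
\ell:\g^{\Ed}\to\g,\qquad\ell(\beta)=\sum_e[R_e,\beta_e].
$$
The next lemma is a form of the classical infinitesimal rigidity of stacked polyhedra.

\begin{lemma}\label{lemma-rigid}
The map $\mathcal{L}$ is injective, its image is $\ker\ell$, and $\ell$ is surjective.
\end{lemma}
\begin{proof}
Suppose $\mathcal{L}(\kappa,\sigma)=0$. Summing around a vertex of the polyhedron gives $\sum\pm\sigma_eR_e=0$, where $e$ runs over the edges at this vertex. The vertex which was added last has three edges, with linearly independent vectors. So $\sigma$ vanishes on them. Repeating this in the reverse order of the construction, we find that $\sigma$ is supported on the initial triangle. The two sides at each vertex of this triangle are independent, so $\sigma=0$. Then $\kappa$ is constant, and hence zero.

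The identity $\ell\circ\mathcal{L}=0$ follows from (\ref{eq-balance}). The image of $[R_e,\cdot\,]$ is the orthogonal complement of $R_e$ for the trace form. As the $R_e$ are not all parallel, $\ell$ is surjective. Finally,
$$
\dim\mathcal{V}=3(2g-3)+(3g-3)=9g-12=\dim\ker\ell. \qedhere
$$
\end{proof}

We fix a complement $\mathcal{B}$ of $\ker\ell$ in $\g^{\Ed}$.

\subsection{The implicit function theorem}
Let $\mathcal{W}$ be the Banach algebra of absolutely convergent Fourier series on the circle $|u|=1$. Let $\mathcal{W}_+$ be the subspace of series which involve only strictly positive powers of $u$. Our unknowns are $(\kappa,\sigma)\in\mathcal{V}$, $\beta\in\mathcal{B}$, and an element $\eta_h\in\mathcal{W}_+\otimes\g$ for every oriented edge $h$. Set
\begin{equation}\label{eq-xi}
\xi_v(z)=\kappa_v+\sum_{h\in v}\eta_h\big(\rho_e/x_h(z)\big),
\end{equation}
where the sum is over all three sides of $v$. When all $\rho_e$ are nonzero, this map is continuous on $P_v(\rho)$ and holomorphic in the interior, including at $z=\infty$.

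For an arbitrary $h\in v$, substituting $x_h=\rho_eu$ in (\ref{eq-xi}) gives
$$
\Xi_h(u)=\kappa_v+\eta_h(1/u)+\sum_{h'\in v,\ h'\ne h}\eta_{h'}\big(\rho_{e'}/x_{h'}\big).
$$
Here $x_{h'}$ is an affine function of $\rho_eu$ with nonzero constant term. So $\rho_{e'}/x_{h'}$ is an element of $\mathcal{W}$ which depends holomorphically on $\rho$ and vanishes at $\rho=0$. Consequently $\Xi_h\in\mathcal{W}\otimes\g$ is a holomorphic function of $(\rho,\kappa,\eta)$ for $\rho$ in a full neighbourhood of $0\in\C^{\Ed}$, and the last sum vanishes at $\rho=0$.

Define $\Psi=(\Psi_e)$, with values in $(\mathcal{W}\otimes\g)^{\Ed}$, by
$$
\Psi_e=\log\Big(\big(\exp(\sigma_eH)\,g_{\bar h}(\rho_e/u)\exp\Xi_{\bar h}(1/u)\exp\beta_e\big)^{-1}\,g_h(\rho_eu)\exp\Xi_h(u)\Big).
$$
This is a holomorphic map near the origin. It vanishes at the origin, since $g_h(0)=g_{\bar h}(0)=n_e$. Its derivative there with respect to the unknowns is
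$$
(\eta,\kappa,\sigma,\beta)\mapsto\big(\eta_h(1/u)-\eta_{\bar h}(u)+\mathcal{L}(\kappa,\sigma)_e-\beta_e\big)_e.
$$
The first two terms account for the negative and the positive Fourier modes. By Lemma \ref{lemma-rigid}, the last two account for the constant modes. So the derivative is an isomorphism of Banach spaces. The equation $\Psi=0$ therefore has a solution $(\eta,\kappa,\sigma,\beta)$ which is holomorphic in $\rho$ and vanishes at $\rho=0$.

\subsection{The obstruction vanishes}

\begin{claim}\label{claim-beta}
We have $\beta=0$ for all small $\rho\in(\C^*)^{\Ed}$.
\end{claim}
\begin{proof}
Let $\Theta_v=(F_v\exp\xi_v)^{-1}d(F_v\exp\xi_v)$, and fix a small $r_0>0$. For an arbitrary $h\in v$ put
$$
\Pi_h=\frac1{2\pi i}\oint_{|x_h|=r_0}\Theta_v.
$$
Cauchy's theorem gives $\sum_{h\in v}\Pi_h=0$. Moreover $\Pi_h\to R_h$ as $\rho\to0$.

Now let $h$ be positive. Define $W$ as in (\ref{eq-neck}), but with the second line multiplied on the right by $\exp\beta_e$. Since $\Psi_e=0$, this map is holomorphic on the neck. The holomorphic form $(a(x)W)^{-1}d(a(x)W)$ equals $\Theta_v$ on the first half of the neck and $\exp(-\beta_e)\Theta_{v'}\exp(\beta_e)$ on the second. The coordinates $x_h$ and $x_{\bar h}$ give opposite orientations to the core circle, so
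$$
\Pi_{\bar h}=-\exp(\beta_e)\,\Pi_h\exp(-\beta_e).
$$
Summing over all edges, we get
$$
0=\sum_e(\Pi_h+\Pi_{\bar h})=\sum_e[\Pi_h,\beta_e]+O(|\beta|^2)=\ell(\beta)+o(1)|\beta|
$$
as $\rho\to0$. Since $\ell$ is injective on $\mathcal{B}$, the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop-glue}}
By Claim \ref{claim-beta}, the equation $\Psi=0$ is exactly (c). The functions $\tau_e=\rho_e\exp(\sigma_e(\rho)/2)$ are holomorphic coordinates near $0\in\C^{\Ed}$, because $\sigma(0)=0$. Fix square roots $\sqrt{q_e}$, and for large $N$ define $\rho(N)$ by $\tau_e=(\sqrt{q_e})^{N_e}$. Then $\rho_e\ne0$ and (b) holds. Property (a) follows from (\ref{eq-xi}), since the norm of $\mathcal{W}$ dominates the supremum norm. In the coordinates $\tau$, the points $\rho(N)$ form a product of sequences of nonzero numbers tending to $0$. Applying the identity theorem one variable at a time gives (d). \qed

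\section{Choosing the loxodromic elements}\label{section-arith}
For $\gamma\in G$ we put $\gamma^\circ=\gamma-\gamma^{-1}$ and $D(\gamma)=(\tr\gamma)^2-4$. The matrix $\gamma^\circ$ is traceless, and its square is the scalar $D(\gamma)$. The purpose of this section is to prove the following lemma.

\begin{lemma}\label{lemma-arith}
Let $K\subset\C$ be a finitely generated field with $\Gamma\subset\SL_2(K)$. For every $n$ there are loxodromic elements $\gamma_1,\dots,\gamma_n\in\Gamma$ such that
\begin{itemize}
\item[(a)] the numbers $D(\gamma_i)$ are independent in $K^*/(K^*)^2$;
\item[(b)] $\tr(\gamma_i^\circ\,\lambda\gamma_j^\circ\lambda^{-1})\ne0$ for all $i\ne j$ and all $\lambda\in\Gamma$.
\end{itemize}
\end{lemma}

\subsection{A $p$-adic embedding}

\begin{claim}\label{claim-embed}
Let $D_1,\dots,D_{n-1}$ be independent in $K^*/(K^*)^2$. There are an odd prime $p$ and an embedding $K\subset\Q_p$ under which $\Gamma\subset\SL_2(\Z_p)$ and every $D_i$ is a non-square unit.
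\end{claim}
\begin{proof}
Choose a finitely generated ring $\mathcal{O}$ with fraction field $K$ which contains $1/2$, the numbers $D_i^{\pm1}$, and the entries of all elements of $\Gamma$. This is possible because $\Gamma$ is finitely generated. After inverting one more element, we may assume that $\mathcal{O}$ is smooth over $\Z$.

Adjoining the square roots of the $D_i$ gives a connected \'etale Galois cover of $\operatorname{Spec}\mathcal{O}$ with group $\{\pm1\}^{n-1}$. We use the Chebotarev theorem for schemes of finite type over $\Z$, see \cite[Chapter 9]{serre}. It says that the closed points with a prescribed Frobenius element have positive density, while those whose residue field is not a prime field have density zero. Prescribing $(-1,\dots,-1)$, we get a homomorphism $\mathcal{O}\to\mathbb{F}_p$ which sends every $D_i$ to a non-square.

By smoothness, the lifts of this homomorphism to $\Z_p$ form a $p$-adic polydisc, possibly of dimension zero. Since $\mathcal{O}$ injects into its completion at the chosen closed point, each nonzero element of $\mathcal{O}$ defines a nonzero analytic function on the polydisc. The ring $\mathcal{O}$ is countable, so by Baire's theorem some lift is injective. This lift extends to $K$.
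\end{proof}

\subsection{Proof of Lemma \ref{lemma-arith}}
Suppose that $\gamma_1,\dots,\gamma_{n-1}$ have been chosen, and apply the claim to $D_i=D(\gamma_i)$. The closure of $\Gamma$ in $\SL_2(\Z_p)$ is an infinite compact $p$-adic Lie group. Its Lie algebra is nonzero and is invariant under the Zariski dense group $\Gamma$, so it equals $\mathfrak{sl}_2(\Q_p)$. Thus the closure is open. For large $k$ it contains
$$
\begin{bmatrix}1&p^k\\0&1\end{bmatrix}\begin{bmatrix}1&0\\p^{k+1}&1\end{bmatrix},
$$
for which $D=p^{2k+1}(4+p^{2k+1})$. Choose $\gamma_n\in\Gamma$ so close to this matrix that $\gamma_n\equiv1\pmod p$ and $D(\gamma_n)$ has valuation $2k+1$. The congruence subgroup of level $p$ is torsion free, so $\gamma_n$ has infinite order. It is not parabolic and $\Gamma$ is discrete, so it is loxodromic.

The valuation of $D(\gamma_n)$ is odd and the $D_i$ are units. This gives (a). Suppose that (b) fails for a pair $i<j=n$. Two traceless $2\times2$ matrices whose product has trace zero anticommute. So $\gamma_i^\circ$ and $\lambda\gamma_n^\circ\lambda^{-1}$ identify the matrix algebra $M_2(\Q_p)$ with the quaternion algebra $(D_i,D(\gamma_n))_{\Q_p}$. But for odd $p$, a non-square unit and an element of odd valuation define a division algebra. This contradiction proves (b), which is symmetric in $i$ and $j$. \qed

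\section{Separating the configuration}\label{section-separate}
It remains to prove Proposition \ref{prop-separate}. In this section we regard $f$, $k_v$ and $m_v$ as taking values in $\PG$. Then $f$ is defined over $\Q$. Closures refer to the Zariski topology.

We identify $\PG$ with the variety of triples of distinct points of $\PP^1$ by
$$
m\mapsto(p_0,p_1,p_2)=(mb_0,mb_1,mb_2).
$$
Let $T_j<\PG$ be the torus fixing the two points $b_i$ with $i\ne j$. Right multiplication by $T_j$ changes only $p_j$, and we call the cosets $mT_j$ \emph{lines}. A \emph{cylinder} is an irreducible closed surface which is right invariant under some $T_j$. A \emph{plane} is a surface of the form $\{p_j=\mathrm{const}\}$.

\subsection{Cubes}
A \emph{cube} is a tuple $(p_0^\pm,p_1^\pm,p_2^\pm)$ of six distinct points of $\PP^1$. Its \emph{corners} are the eight elements $p^\varepsilon=(p_0^{\varepsilon_0},p_1^{\varepsilon_1},p_2^{\varepsilon_2})$ of $\PG$, where $\varepsilon\in\{+,-\}^3$. We write $p^+$ and $p^-$ for the two corners with constant signs. Together they determine the cube.

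\begin{lemma}\label{lemma-cube}
For each $\varepsilon$ let $Z_\varepsilon$ be a proper closed subset of $\PG$. Let $\mathcal{Q}$ be the set of cubes with $p^\varepsilon\in Z_\varepsilon$ for all $\varepsilon$.
\begin{itemize}
\item[(a)] If no $Z_\varepsilon$ contains a plane, then $\dim\mathcal{Q}\le3$.
\item[(b)] If no $Z_\varepsilon$ contains a cylinder, then $\dim\mathcal{Q}\le2$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Suppose $\dim\mathcal{Q}\ge4$. Then the pairs $(p^+,p^-)$ fill a dense open subset of $Z\times Z'$, where $Z\subset Z_{+++}$ and $Z'\subset Z_{---}$ are irreducible surfaces. Two of the coordinates, say $p_1$ and $p_2$, are algebraically independent on $Z$. Since $Z'$ is not a plane, $p_0$ is non-constant on it. So the corners $(p_0^-,p_1^+,p_2^+)$ are dense in $\PG$, which is a contradiction.

(b) A proper closed set containing infinitely many lines contains a cylinder. Hence the union $\mathcal{U}$ of all lines contained in some $Z_\varepsilon$ has dimension at most one. The cubes with $p^+,p^-\in\mathcal{U}$ form a set of dimension at most two. If $p^+\notin\mathcal{U}$, then each of the three lines through $p^+$ meets every $Z_\varepsilon$ in a finite set. The three corners adjacent to $p^+$ lie on these lines, so $p^+$ determines $p_0^-,p_1^-,p_2^-$ up to finitely many choices. As $p^+\in Z_{+++}$, these cubes also form a set of dimension at most two. The case $p^-\notin\mathcal{U}$ is the same.
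\end{proof}

\subsection{The incidence surfaces}
For $k\in\PG$, let $\Hy_k$ be the closure of
$$
\{f(z')\,k\,f(z)^{-1}:z,z'\in P\}.
$$
It is irreducible and has dimension at most two.

\begin{lemma}\label{lemma-H}
The variety $\Hy_k$ is not a cylinder.
\end{lemma}
\begin{proof}
Suppose it is right invariant under $T_0$, say. Identify $\PG/T_0$ with the variety of pairs of distinct points of $\PP^1$. The image of $\Hy_k$ lies in an irreducible closed curve $\mathcal{C}'$. By Lemma \ref{lemma-irr}, the closure $\mathcal{C}$ of $\{kf(z)^{-1}(b_1,b_2):z\in P\}$ is a curve. We have $f(z')\mathcal{C}=\mathcal{C}'$ for every $z'$. By Lemma \ref{lemma-irr} again, $\mathcal{C}$ is invariant under $\PG$. This is impossible, as $\PG$ is transitive on pairs.
\end{proof}

For $\lambda\in\PG\setminus\{1\}$ put
$$
Z(\lambda)=\{m\in\PG:\ m^{-1}\lambda m\in\Hy_1\}.
$$
We call $\lambda$ \emph{exceptional} if $Z(\lambda)$ contains a cylinder. This depends only on the conjugacy class of $\lambda$.

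\begin{lemma}\label{lemma-exc}
Each $Z(\lambda)$ is a proper subset of $\PG$, and only finitely many conjugacy classes are exceptional. If $Z(\lambda)$ contains the plane $\{p_j=c\}$, then $\lambda$ fixes $c$.
\end{lemma}
\begin{proof}
We first show that $\Hy_1$ is not invariant under conjugation. Otherwise it is the closure of a single nontrivial conjugacy class, since these have dimension two. As it contains the identity, this is the unipotent class. Letting $z'\to z$, we find that $df\,f^{-1}$ is nilpotent. This contradicts (\ref{eq-form}). In particular $\Hy_1$ contains no nontrivial conjugacy class, and so $Z(\lambda)\ne\PG$.

Suppose $Z(\lambda)$ contains a cylinder invariant under $T_j$. The map $m\mapsto m^{-1}\lambda m$ has one-dimensional fibres. So the image of the cylinder is a subset of $\Hy_1$ of positive dimension, which lies in the class of $\lambda$ and is invariant under conjugation by $T_j$. If infinitely many classes were exceptional, then for some $j$ these subsets would be dense in $\Hy_1$. Thus $\Hy_1$ would be invariant under conjugation by $T_j$, and by (\ref{eq-sym}) under all three tori. They generate $\PG$, which contradicts the first paragraph.

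Finally, each component of $Z(\lambda)$ is left invariant under the identity component of the centraliser of $\lambda$. This group has the same fixed points in $\PP^1$ as $\lambda$, and the last assertion follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop-separate}}
Let $K\subset\C$ be a finitely generated field which contains $\omega$, the entries of the elements of $\Gamma$, the entries of all $k_v$ and $n_e$, and the eigenvalues of the lifts to $G$ of the exceptional elements. The last set is finite by Lemma \ref{lemma-exc}. Choose the elements $\gamma_e$, $e\in\Ed$, by Lemma \ref{lemma-arith}. Put $\delta_e=q_e-q_e^{-1}$, so that
$$
\delta_e^2=D(\gamma_e),\qquad y_eHy_e^{-1}=\gamma_e^\circ/\delta_e.
$$

\begin{claim}\label{claim-elliptic}
The elliptic curves $E_e$ are pairwise disjoint.
\end{claim}
\begin{proof}
Suppose $w\in y_eAn_e\cap\lambda y_{e'}An_{e'}$, with $e\ne e'$ and $\lambda\in\Gamma$. Then $wR_ew^{-1}=\gamma_e^\circ/\delta_e$ and $wR_{e'}w^{-1}=\lambda\gamma_{e'}^\circ\lambda^{-1}/\delta_{e'}$. Hence
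$$
\delta_e\delta_{e'}\tr(R_eR_{e'})=\tr(\gamma_e^\circ\,\lambda\gamma_{e'}^\circ\lambda^{-1}).
$$
Both traces lie in $K$, and the right hand side is nonzero by Lemma \ref{lemma-arith}(b). So $\delta_e\delta_{e'}\in K$, contrary to Lemma \ref{lemma-arith}(a).
\end{proof}

We still have to choose the $\alpha_h$. Let $\mathcal{P}$ be the irreducible variety of all tuples $(p_h^+,p_h^-)_h$ of distinct points of $\PP^1$. Since $\Gamma$ is Zariski dense and the $\alpha_h$ are chosen independently, the tuples (\ref{eq-points}) which come from configurations are dense in $\mathcal{P}$. We will show that those coming from non-separated configurations lie in a proper closed subset.

A point of $\mathcal{P}$ consists of one cube for each face $v$, formed by the points $p_h^\pm$ with $h\in v$. Different faces involve disjoint sets of coordinates. For a configuration, $m_v$ is the corner $p^+$ of the cube of $v$.

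Fix a face $v$, and note that its sides lie on three different edges $e_0,e_1,e_2$. By Lemma \ref{lemma-arith}(a), for every $\varepsilon\in\{+,-\}^3$ there is a field automorphism $\theta_\varepsilon$ of $\C$ over $K$ which sends $\delta_{e_j}$ to $\varepsilon_j\delta_{e_j}$ and fixes the other $\delta_e$. Changing the sign of $\delta_e$ exchanges the two fixed points of every $\Gamma$-conjugate of $\gamma_e$. Therefore
$$
\theta_\varepsilon(m_v)=p^\varepsilon,\qquad \theta_\varepsilon(\lambda)=\lambda\quad\text{for all }\lambda\in\Gamma.
$$
For another face $v'$, the element $\theta_\varepsilon(m_{v'})$ is a corner $m_{v'}^\varepsilon$ of the cube of $v'$. Which corner it is depends only on $\varepsilon$ and on the edges shared by $v$ and $v'$.

By Claim \ref{claim-elliptic}, a configuration can fail to be separated in only three ways, each involving some face $v$. In each case we derive a constructible condition on the point of $\mathcal{P}$. We then check that, once the other cubes are fixed, this condition confines the cube of $v$ to a set of dimension at most five.

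\vskip .1cm
\noindent
\textbf{Case 1: Two cubics meet.}
Suppose $m_vf(z)k_v=\lambda m_{v'}f(z')k_{v'}$, with $v'\ne v$ and $\lambda\in\Gamma$. Put $k=k_{v'}k_v^{-1}$. Applying the automorphisms $\theta_\varepsilon$, we see that
\begin{equation}\label{eq-case1}
\text{there is $\lambda\in\PG$ such that $p^\varepsilon\in\lambda\,m_{v'}^\varepsilon\Hy_k$ for all $\varepsilon$.}
\end{equation}
Left translations preserve cylinders. So by Lemmas \ref{lemma-H} and \ref{lemma-cube}(b), each $\lambda$ allows a set of cubes of dimension at most two. The cubes satisfying (\ref{eq-case1}) have dimension at most $3+2=5$.

\vskip .1cm
\noindent
\textbf{Case 2: A cubic meets an elliptic curve.}
Suppose $m_vf(z)k_v\in\lambda y_eAn_e$, where $e$ is any edge and $\lambda\in\Gamma$. Put $(l_1,l_2)=k_vn_e^{-1}(o_1,o_2)$ and $(c_1,c_2)=\lambda y_e(o_1,o_2)$. Let $\mathcal{C}$ be the closure of $\{f(z)(l_1,l_2):z\in P\}$ in the variety of pairs of distinct points. This is an irreducible curve defined over $K$. The element $m_v$ lies in
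$$
Z(c_1,c_2)=\{m\in\PG:\ m^{-1}(c_1,c_2)\in\mathcal{C}\}.
$$
For any two distinct points $c_1,c_2$, this set is an irreducible surface which is left invariant under the torus fixing them. If it were a plane $\{mb_j=c\}$, then $c$ would equal some $c_i$, and $f(z)l_i=b_j$ for all $z$. This contradicts Lemma \ref{lemma-irr}, so it is not a plane.

The automorphism $\theta_\varepsilon$ exchanges $c_1$ and $c_2$ if it changes the sign of $\delta_e$, and fixes them otherwise. Write $(c_1,c_2)^\varepsilon$ for a pair reordered by this rule. Then
\begin{equation}\label{eq-case2}
\text{there are $c_1\ne c_2$ such that $p^\varepsilon\in Z\big((c_1,c_2)^\varepsilon\big)$ for all $\varepsilon$.}
\end{equation}
By Lemma \ref{lemma-cube}(a), the cubes satisfying (\ref{eq-case2}) have dimension at most $2+3=5$.

\vskip .1cm
\noindent
\textbf{Case 3: A cubic meets itself.}
Suppose $m_vf(z')k_v=\lambda m_vf(z)k_v$, with $z\ne z'$ and $\lambda\in\Gamma$. Since $f$ is injective in $\PG$, the image of $\lambda$ in $\PG$ is nontrivial. Applying $\theta_\varepsilon$ gives
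\begin{equation}\label{eq-case3}
p^\varepsilon\in Z(\lambda)\quad\text{for all }\varepsilon.
\end{equation}
By Lemma \ref{lemma-cube}(b), the cubes which satisfy (\ref{eq-case3}) for some non-exceptional $\lambda\in\PG\setminus\{1\}$ have dimension at most $3+2=5$.

Suppose instead that our $\lambda\in\Gamma$ is exceptional. By the choice of $K$, its fixed points lie in $\PP^1(K)$. None of the points $p_h^\pm$ does. So the cube satisfies (\ref{eq-case3}) for an exceptional $\lambda$ which fixes none of its six points. For any such cube and $\lambda$, Lemma \ref{lemma-exc} shows that the corners lie in those components of $Z(\lambda)$ which are not planes. Exceptional elements form a set of dimension at most two. By Lemma \ref{lemma-cube}(a), these cubes have dimension at most $2+3=5$.

\vskip .1cm
The variety of cubes has dimension six. Thus each of the above conditions defines a constructible subset of $\mathcal{P}$ of positive codimension. There are finitely many conditions, since they are indexed by faces and edges and no longer refer to $\Gamma$. Any configuration outside the closure of their union is separated. \qed

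\end{document}
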